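\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate,tikz}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fu}{\mathfrak{u}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[Irreducible 4-manifolds with negative $c_1^2$]{Irreducible 4-manifolds with order two fundamental group and arbitrarily negative $c_1^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The geography of irreducible $4$--manifolds with finite fundamental group has been studied inside the region $e\geq\frac32|\sigma|$. We show that this inequality fails by an amount proportional to $e$ when the fundamental group has order two. For every odd $m\geq3$ and every $n$ with $5m+4<n\leq 6m+3$, we construct infinitely many irreducible manifolds with $\pi_1=\Z_2$ and intersection form $m\langle1\rangle\oplus n\langle-1\rangle$. We also construct irreducible spin manifolds with finite fundamental group and $c_1^2=2e+3\sigma$ arbitrarily negative, so the $3/2$--conjecture does not extend to finite groups. Irreducibility is detected by Miyazawa's degree in Real Seiberg--Witten theory. We follow this degree through a sequence of surgeries that turns a connected sum of real algebraic surfaces into a manifold with a free involution.
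\end{abstract}

\maketitle

\section{Introduction}

A closed smooth $4$--manifold is \emph{irreducible} if each of its connected sum decompositions has a summand homeomorphic to $S^4$. The geography problem asks which Euler characteristics $e$ and signatures $\sigma$ occur for irreducible manifolds with a given fundamental group. For finite groups, work on this problem has taken place in the region where $c_1^2=2e+3\sigma$ is non-negative for both orientations, that is, where
\begin{equation}\label{eq:32}
 e\geq\tfrac32|\sigma|.
\end{equation}
The $3/2$--conjecture asserts \eqref{eq:32} for irreducible simply--connected spin manifolds, and the same bound has been proposed without the spin hypothesis; see \cite{Scorpan,Stern}. Some condition on $\pi_1$ is needed, as $S^2\times\Sigma_g$ shows.

For the group $\Z_2$, much of the region \eqref{eq:32} has been filled. Building on work of Baykur, Stipsicz and Szab\'o \cite{BSS}, Arabadji and Morgan realized all but seven of its points with odd intersection form \cite{AM1}, and most of its points with even intersection form \cite{AM2}. These papers prove irreducibility by showing that the double cover is minimal symplectic and applying \cite{HamiltonKotschick}. Taubes' theorem \cite{Taubes} then forces $c_1^2\geq0$. This leaves the question of whether the line $c_1^2=0$ bounds the geography or only the method.

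We show that it bounds only the method. Let $L_2$ be the spin rational homology sphere with $\pi_1=\Z_2$, and put $R_{m,n}=L_2\#m\CP^2\#n\CPb$. Then $c_1^2(R_{m,n})=5m+4-n$.

\begin{theorem}\label{thm:odd}
Let $m\geq3$ be odd and let $5m+4<n\leq6m+3$. Then there are infinitely many pairwise non-diffeomorphic irreducible smooth manifolds homeomorphic to $R_{m,n}$.
\end{theorem}

The smallest case is $R_{3,20}$, with $c_1^2=-1$. On the edge $n=6m+3$ we have $e=7m+5$ and $|\sigma|=5m+3$. So irreducible manifolds with $\pi_1=\Z_2$ satisfy no inequality $e\geq\lambda|\sigma|-C$ with $\lambda>7/5$, whatever the constant $C$. The inequality \eqref{eq:32} also fails for spin manifolds if we allow larger finite groups.

\begin{theorem}\label{thm:spin}
For every $k\geq1$ there is an irreducible closed spin $4$--manifold with fundamental group $(\Z_2)^{6k+1}$ and $c_1^2=-8k$. For $k=1$ its intersection form can be taken to be $44(-E_8)\oplus85H$.
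\end{theorem}

\subsubsection*{Our contribution}
We know of no irreducible manifold in the literature that has finite fundamental group and violates \eqref{eq:32}. Our arguments do not reach even $m$, or spin manifolds with $\pi_1=\Z_2$, and they say nothing about simply--connected manifolds.

The invariant we use comes from the Real Seiberg--Witten theory of Tian and Wang \cite{TianWang} and Nakamura \cite{Nakamura}. Miyazawa \cite{Miyazawa} defined its degree, proved a gluing theorem, and computed the degree for twist-roll spun knots. Baraglia \cite{Baraglia} showed that it survives connected sums of real algebraic surfaces, and proved a formula for sums along fixed tori. These authors, and later Jo and Tagliente \cite{JoTagliente}, used the degree to distinguish involutions, and we obtain infinite families by their method. The behavior of the degree of a $2$--knot under surgery was studied by Miyazawa, Park and Taniguchi \cite{MPT}. Rim surgery is due to Fintushel and Stern \cite{FSrim}, and circle sums of free involutions appear in \cite{BSS}. What is new here is the use of curves in the fixed surface to select and reweight Real spin$^c$ structures, and the resulting proofs of irreducibility.

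\subsubsection*{Methods}
We begin with an equivariant connected sum of real algebraic surfaces and blow it up at fixed points. The blow-ups make $c_1^2$ negative, and they also cancel the normal Euler numbers of the fixed surfaces. We compress the fixed surfaces to spheres and remove these by surgery, which makes the involution free. The degree remains non-zero throughout. This shows that the quotient has no simply--connected summand with $b_2^+>0$.

In the spin case nothing more is needed. In the odd case we must exclude negative definite summands. As in ordinary Seiberg--Witten theory, such a summand would pair off the basic structures, with equal invariants in each pair. We break this symmetry by rim surgery, which triples the degree of half of the structures and leaves the other half alone.

\subsubsection*{Outline of paper}
Section \ref{sec:background} states the results we quote. Section \ref{sec:surgery} proves the surgery formulas and the irreducibility criterion. Theorem \ref{thm:odd} is proved in Section \ref{sec:odd}, and Theorem \ref{thm:spin} in Section \ref{sec:spin}.

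\section{Background}\label{sec:background}

\subsubsection*{Conventions}
Manifolds of dimension three and four are smooth and oriented, and their involutions preserve orientation. For a space with an involution $\tau$, we write $H^k_-$ for the $(-1)$--eigenspace of $\tau^*$ on real cohomology. The \emph{Euler number} of a surface in a $4$--manifold is its normal Euler number, which is an integer even if the surface is non-orientable.

\subsection{Topological classification}
Hambleton and Kreck \cite{HambletonKreck} showed that a closed smooth $4$--manifold with $\pi_1=\Z_2$ is determined up to homeomorphism by its intersection form and $w_2$--type. We only need type $(i)$: if the universal cover of $X$ is not spin, then $X$ is homeomorphic to $R_{m,n}$ with $m=b_2^+(X)$ and $n=b_2^-(X)$. See \cite[Section 2.1]{BSS}.

\subsection{Real Seiberg--Witten machinery}
A \emph{Real manifold} will be a closed connected $4$--manifold $M$ with an involution $\tau$ such that $H^1_-(M)=0$ and the fixed set $F$ is a surface, possibly empty or disconnected. Let $b^+_\tau(M)$ be the dimension of a maximal positive definite subspace of $H^2_-(M)$.

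A Real spin$^c$ structure is a spin$^c$ structure with an antilinear involution of the spinor bundles that covers $\tau$ and respects the metric and Clifford multiplication. We call an isomorphism class of these a \emph{structure}. The Chern class $c(\fs)$ of a structure lies in $H^2_-(M)$. We recall the following facts from \cite[Section 2]{Baraglia} and \cite[Section 2.1]{Miyazawa}.
\begin{itemize}
\item If structures exist, they form a torsor over the group $H^2_{\Z_2}(M;\Z_-)$ of Real line bundles. Here $\Z_-$ is the sign module. The fixed vectors of a Real line bundle $L$ form a real line bundle $L_\R$ over $F$.
\item A spin structure with a lift of $\tau$ of square $-1$ determines a structure, called \emph{Real spin}. If $F\neq\emptyset$, every lift of $\tau$ to a spin structure has square $-1$.
\item If $F\neq\emptyset$, every spin$^c$ structure with $\tau^*\fs\cong\bar\fs$ underlies a structure. If $b_1(M)=0$, a spin$^c$ structure underlies at most one structure.
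\end{itemize}

The invariant part of the monopole map defines the Real Bauer--Furuta invariant, a stable map
\[
 S^{d}\longrightarrow S^{b},\qquad d=\frac{c(\fs)^2-\sigma(M)}8,\quad b=b^+_\tau(M).
\]
We let $\deg(M,\fs)$ be the absolute value of its degree if $d=b$, and zero otherwise. We call $\fs$ \emph{basic} if $\deg(M,\fs)\neq0$. Conjugate structures have the same degree. A basic structure admits a solution of the unperturbed Seiberg--Witten equations for every invariant metric, so the usual curvature estimate shows that there are finitely many basic structures.

\begin{theorem}[Baraglia {\cite[Theorems 1.6, 1.7, Proposition 1.9, Section 9]{Baraglia}}]\label{thm:baraglia}
Let $\fs$ be a structure with $d=b$ on a Real manifold $M$.
\begin{enumerate}[(i)]
\item If $b=0$, then $\deg(M,\fs)$ is odd.
\item If $b=2$ and $\fs$ is Real spin, then $\deg(M,\fs)\equiv2\bmod4$.
\item If $b>0$ is even, $b_1(M)=0$, $b_2^+(M)=2b-1$, and the ordinary Seiberg--Witten invariant of $\fs$ is odd, then $\deg(M,\fs)\equiv2\bmod4$.
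\item Let $M=B\#S^4\#B$, where $\tau$ is linear on $S^4$, fixes a $2$--sphere, and exchanges the two copies of $B$. If $\fs=\fu\#\bar\fu$, then its Real Bauer--Furuta map is the ordinary Bauer--Furuta map of $(B,\fu)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Miyazawa {\cite[Theorem 2.12]{Miyazawa}}]\label{thm:gluing}
Let a Real manifold be decomposed as $M=V_0\cup_YV_1$, where $V_0$, $V_1$ and $Y$ are connected and invariant and have $H^1_-=0$. For any structure on $M$, the Real Bauer--Furuta invariant of $M$ is obtained by pairing the relative invariants of $V_0$ and $V_1$, using the Spanier--Whitehead duality between the Real Floer homotopy types of $Y$ and $-Y$.
\end{theorem}

Throughout the paper, $J$ is the $(-2,3,7)$--pretzel knot and $Y_J$ is its double branched cover, which is the homology sphere $\Sigma(2,3,7)$ up to orientation. The double branched covers in the next statement are homology spheres, so each has one structure.

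\begin{theorem}[Miyazawa {\cite[Theorems 4.32, 4.44]{Miyazawa}}]\label{thm:spun}
The double covers of $S^4$ branched along the $0$--twist spin and the $2$--twist spin of $J$ have degrees $1$ and $3$, respectively. The double cover $\Sigma$ branched along the $0$--twist $1$--roll spin of $J$ is a homotopy sphere of degree $3$.
\end{theorem}

The next two lemmas are standard computations.

\begin{lemma}\label{lem:psc}
If $M$ has an invariant metric of positive scalar curvature and $d=b=0$, then $\deg(M,\fs)=1$.
\end{lemma}

\begin{proof}
By the Weitzenb\"ock formula all solutions are reducible. Since $H^1_-(M)=0$ and $b=0$, there is exactly one in the Coulomb slice. The Dirac operator at this solution is injective and has index zero, so the linearized equations are invertible there.
\end{proof}

\begin{lemma}\label{lem:kahler}
Let $S$ be a simply--connected smooth projective surface with $p_g$ odd and an antiholomorphic involution. Then $b^+_\tau(S)=p_g+1$, and the canonical structure $\fs_0$ and its conjugate $\fs_0\otimes K$ are basic. If $K$ is trivial or ample, there are no other basic structures. Each component $F_i$ of the fixed set has Euler number $-e(F_i)$.
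\end{lemma}

\begin{proof}
Choose a K\"ahler form with $\tau^*\omega=-\omega$, taking $[\omega]=K$ if $K$ is ample. Since $\tau^*$ exchanges $H^{2,0}$ and $H^{0,2}$, we have $b^+_\tau=p_g+1$. This equals $(K^2-\sigma)/8$, and the ordinary invariant of $\fs_0$ is $\pm1$, so Theorem \ref{thm:baraglia}(iii) applies.

Suppose $K$ is trivial or ample, and let $c$ be the Chern class of a basic structure. Then $c^2=K^2$ because $d=b$. The description of solutions on a K\"ahler surface \cite[Chapter 7]{Morgan} shows that $c$ has type $(1,1)$ and $|c\cdot\omega|\leq K\cdot\omega$. The Hodge index theorem gives $c=\pm K$. Finally, multiplication by $i$ identifies the tangent and normal bundles of $F_i$, with the opposite of the normal orientation.
\end{proof}

\subsection{Algebraic invariants of a quotient}

\begin{lemma}\label{lem:numbers}
Let $M$ be a Real manifold with a free involution and a basic structure $\fs$, and suppose $X=M/\tau$ has $b_1(X)=0$. Then
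\[
 b_2^+(X)=b^+_\tau(M)-1\qquad\text{and}\qquad c_1^2(X)=\tfrac12c(\fs)^2 .
\]
\end{lemma}

\begin{proof}
We have $b_1(M)=0$, and $e$ and $\sigma$ double in the cover. Hence $b_2^+(M)=2b_2^+(X)+1$, which gives the first formula. The equation $d=b$ now reads $c(\fs)^2=2\sigma(X)+8(b_2^+(X)+1)=4e(X)+6\sigma(X)$.
\end{proof}

\section{The degree under equivariant surgery}\label{sec:surgery}

Let $r$ be a rotation of $D^3$ and $S^2$ through the angle $\pi$, and let $a$ be the map $z\mapsto-z$ on $D^2$ and $S^1$. There are five \emph{standard pieces}:
\begin{gather*}
 (D^4,\operatorname{diag}(1,1,-1,-1)),\qquad (S^1\times D^3,a\times1),\qquad(D^2\times S^2,a\times1),\\
 (S^1\times D^3,1\times r),\qquad(D^2\times S^2,1\times r).
\end{gather*}
In a Real manifold, the first four occur as neighborhoods of a fixed point, an invariant circle on which $\tau$ acts freely (a \emph{free circle}), a fixed sphere of Euler number zero, and a two-sided simple closed curve in $F$. We also use the knotted piece
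\[
 Z=S^1\times Y_J^\circ ,
\]
where $Y_J^\circ$ is the complement in $Y_J$ of an open ball about a fixed point, and $\tau$ acts on the second factor. Its boundary is $(S^1\times S^2,1\times r)$ and its fixed set is an annulus.

We perform the following equivariant operations. A \emph{connected sum} is always taken at fixed points, and a \emph{circle sum} along free circles. \emph{Surgery} on a free circle or on a fixed sphere exchanges the second and third pieces. \emph{Surgery} on a two-sided curve in $F$ replaces the fourth piece by the fifth, and compresses $F$ along the curve. \emph{Rim surgery} along such a curve replaces the fourth piece by $Z$, and does not change $F$ as an abstract surface. This section determines what these operations do to the degree.

\begin{theorem}\label{thm:surgery}
The operations above take Real manifolds to Real manifolds. The space $H^2_-$ with its intersection form is additive under the sums, and is unchanged by the surgeries. Moreover:
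\begin{enumerate}[(a)]
\item Structures on a connected sum or circle sum correspond to pairs of structures on the summands. Chern classes add and degrees multiply.
\item Surgery on a free circle or on a fixed sphere of Euler number zero induces a bijection of structures that preserves Chern classes and degrees.
\item The neighborhood of a two-sided curve $\alpha\subset F$ has two structures. Call the restriction of $\fs$ to it the \emph{parity} of $\fs$ along $\alpha$. Then $\fs$ and $\fs\otimes L$ have the same parity if and only if $w_1(L_\R)[\alpha]=0$.
\item Structures on the result of surgery on $\alpha$ correspond to the structures on $M$ of one parity along $\alpha$, with the same Chern classes and degrees. Either parity can be selected by the choice of framing.
\item Rim surgery along a curve $\beta$ induces a bijection of structures that preserves Chern classes. It multiplies the degree by $3$ for one parity along $\beta$, and by $1$ for the other. Two structures have the same parity along any given two-sided curve of $F$ after the rim surgery if and only if they did before.
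\end{enumerate}
\end{theorem}

\subsection{Gluing along necks}
A \emph{neck} is a closed connected $3$--manifold $Y$ with an involution, such that $H^*_-(Y)=0$ and there is an invariant metric of positive scalar curvature. The boundaries of the standard pieces are necks.

\begin{lemma}\label{lem:neck}
Let $V$ be a compact connected $4$--manifold with involution, bounded by a neck, with $H^1_-(V)=0$. Each structure on $V$ has a degree $\deg(V,\fs)\in\Z_{\geq0}$, with the following property. If $M=V_0\cup_YV_1$ is a union of two such manifolds, then structures on $M$ correspond to pairs $(\fs_0,\fs_1)$ with isomorphic restrictions to $Y$, and
\[
 \deg(M,\fs)=\deg(V_0,\fs_0)\deg(V_1,\fs_1).
\]
Also $H^*_-(M)=H^*_-(V_0)\oplus H^*_-(V_1)$, and this splitting is orthogonal in degree two.
\end{lemma}

\begin{proof}
The last statement follows from the Mayer--Vietoris sequence. Since $H^1_-(Y)=0$, a Real gauge transformation on $Y$ has the form $\pm e^{if}$ with $f\circ\tau=-f$, so it extends over $V_0$. Hence a compatible pair glues in exactly one way.

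Give $Y$ its metric of positive scalar curvature. The invariant Coulomb slice contains no harmonic $1$--forms, so the Chern--Simons--Dirac functional has a single critical point there. It is reducible, and it is non-degenerate because the Dirac operator is invertible. As in \cite{Manolescu}, the Floer homotopy type is therefore a sphere. So the relative invariant of $V$ lies in a stable homotopy group $\pi^s_i$ of spheres. Define $\deg(V,\fs)$ to be its absolute value if $i=0$, and zero otherwise.

By Theorem \ref{thm:gluing}, the invariant of $M$ is, up to sign, the product of the two relative invariants in $\pi^s_{i_0+i_1}$. This gives the formula when $i_0=i_1=0$. If $i_0+i_1\neq0$, both sides vanish by definition. If $i_0=-i_1\neq0$, one factor lies in a negative stem, and both sides vanish again.
\end{proof}

\begin{lemma}\label{lem:pieces}
The piece $(S^1\times D^3,1\times r)$ and the neck $(S^1\times S^2,1\times r)$ each have two structures, which correspond under restriction and differ by the complexified M\"obius bundle of $S^1$. The other four standard pieces and the other two boundary necks each have one structure. Every structure on a standard piece has degree one.
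\end{lemma}

\begin{proof}
All five pieces embed equivariantly in $S^4$ with a linear involution fixing a $2$--sphere, so structures exist. The group $H^j_{\Z_2}(\mathrm{pt};\Z_-)$ is $\Z_2$ for odd $j$ and zero for even $j$. Hence $H^2_{\Z_2}(\,\cdot\,;\Z_-)$ vanishes for a point, and for a fixed circle it is $\Z_2$, generated by the complexified M\"obius bundle. It vanishes for a free circle, whose quotient has dimension one. Multiplying a connected space by $S^2$, with either of our actions, does not change this group. This follows from the split Gysin sequence, since $H^0_{\Z_2}(\,\cdot\,;\Z_-)=0$. The count of structures follows.

The double of a standard piece is $S^4$, $S^1\times S^3$ or $S^2\times S^2$, with an involution that preserves the usual metric and is homotopic to the identity. The doubled structure has $d=b=0$, so it has degree one by Lemma \ref{lem:psc}. By Lemma \ref{lem:neck}, each half has degree one.
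\end{proof}

\subsection{The knotted piece}
Let $\rho$ be the diffeomorphism of $S^1\times S^2$ that rotates $\{\theta\}\times S^2$ through the angle $\theta$ about the axis of $r$. It commutes with $1\times r$.

\begin{lemma}\label{lem:Z}
The piece $Z$ has $H^*_-(Z)=0$. It has two structures, which restrict to the two structures on its boundary. Their degrees are $1$ and $3$. The map $\rho$ exchanges the two structures on the boundary.
\end{lemma}

\begin{proof}
Choose a map $Y_J^\circ\to D^3$ that is the identity on the boundary and takes the fixed arc homeomorphically to the axis. Since $D^3$ is convex, such a map exists and can be made equivariant by averaging. It is a homology equivalence, because $Y_J$ is a homology sphere. Its product with $S^1$ is an equivariant map
\[
 \pi\colon Z\to S^1\times D^3
\]
that induces isomorphisms on homology, and hence on $H^*_{\Z_2}(\,\cdot\,;\Z_-)$. Since $Z$ has a Real spin structure, the first two statements follow from Lemma \ref{lem:pieces}.

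The double branched covers of the $0$--twist and $2$--twist spins of $J$ are $Z\cup_{\mathrm{id}}(D^2\times S^2)$ and $Z\cup_\rho(D^2\times S^2)$. By Theorem \ref{thm:spun} and Lemmas \ref{lem:neck} and \ref{lem:pieces}, their structures restrict to structures on $Z$ of degrees $1$ and $3$. These must be distinct, and their boundary values differ by $\rho$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surgery}]
Each operation removes standard pieces and glues along a neck. The standard pieces and $Z$ have $H^*_-=0$, so Lemma \ref{lem:neck} gives the statements about $H^1_-$, $H^2_-$ and Chern classes. Write $M=V\cup P$ with $P$ a standard piece. By Lemmas \ref{lem:neck} and \ref{lem:pieces}, restriction identifies the structures on $M$ with those structures on $V$ whose boundary value extends over $P$, and it preserves degrees. Every boundary value extends, except when $P=(D^2\times S^2,1\times r)$, in which case exactly one of the two does. This proves (a), (b) and the first part of (d). The second part of (d) follows by changing the framing by $\rho$. Part (c) is contained in Lemma \ref{lem:pieces}.

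For (e), let $M'=V\cup Z$, and let $\fs'$ be the structure on $M'$ that agrees with $\fs$ on $V$. Lemma \ref{lem:Z} shows that $\fs\mapsto\fs'$ is a bijection with the stated effect on degrees. Extend $\pi$ by the identity of $V$ to a map $M'\to M$. Then $(\fs\otimes L)'=\fs'\otimes\pi^*L$, since the two sides agree on $V$. The map $\pi$ is a homeomorphism of the fixed sets, so the last statement follows from (c).
\end{proof}

\subsection{Detecting irreducibility}

\begin{proposition}\label{prop:irreducible}
Let $X$ be a closed $4$--manifold with finite fundamental group. Suppose that a connected double cover $M$ of $X$, with its deck transformation, has a basic structure. If $X$ is not irreducible, then:
\begin{enumerate}[(i)]
\item $X$ is not spin;
\item there is a non-zero class $x\in H^2_-(M)$ such that, for every basic structure $\ft$, there is a structure $\ft'$ with $c(\ft')=c(\ft)\pm2x$ and $\deg(M,\ft')=\deg(M,\ft)$.
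\end{enumerate}
\end{proposition}

\begin{proof}
Write $X=A\#B$, with neither summand homeomorphic to $S^4$. A finite group is not a non-trivial free product, so we may assume that $B$ is simply--connected. Then $b_2(B)>0$ by Freedman's theorem. The cover $M$ is obtained from a connected double cover $\widetilde A$ of $A$ by attaching two copies of $B$ at an orbit.

Perform surgery on a free circle of $\widetilde A$, obtaining a Real manifold $A'$ with fixed points. By an equivariant isotopy, move the orbit into a small invariant ball about a fixed point. This shows that the same surgery turns $M$ into the connected sum of the Real manifolds $A'$ and $N=B\#S^4\#B$. By Theorem \ref{thm:surgery}(a,b), structures on $M$ correspond to pairs of structures on $A'$ and $N$, and degrees multiply.

The structures on $N$ are the $\fu\#\bar\fu$, for spin$^c$ structures $\fu$ on $B$. Suppose that $\fu\#\bar\fu$ has $d=b$. By Theorem \ref{thm:baraglia}(iv), its degree is the absolute value of the degree of an $S^1$--equivariant map
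\[
 f\colon(\R^p\oplus\C^{q+l})^+\to(\R^{p+b_2^+(B)}\oplus\C^q)^+,\qquad
 2l=\frac{c_1(\fu)^2-\sigma(B)}4=b_2^+(B),
\]
which is a linear inclusion on the fixed sets. In $S^1$--equivariant cohomology, $f$ pulls the Thom class of the target back to $\deg f$ times the Thom class of the source. Restrict this equation to the fixed sphere of the source, and let $U$ generate $H^2(BS^1)$. We find that $(\deg f)U^{q+l}$ is zero if $b_2^+(B)>0$, and is $\pm U^q$ if $b_2^+(B)=0$.

Since $M$ has a basic structure, $B$ must be negative definite. By Donaldson's theorem \cite{Donaldson}, $H^2(B;\Z)$ has an orthogonal basis $E_1,E_2,\dots$ of classes of square $-1$. This proves (i). The basic structures on $N$ are exactly those with $c_1(\fu)=\sum\pm E_i$, and they all have degree one. Changing the sign of $E_1$ proves (ii), with $x=E_1-\tau^*E_1$.
\end{proof}

\subsection{Removing the fixed set}\label{sec:remove}
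We record the topological effect of our operations. Euler numbers add under connected sum of fixed components. Rim surgery preserves them, because the homology equivalence $\pi$ can be chosen to identify the normal bundles of the fixed sets. Surgery on a non-separating curve of $F$ also preserves them, because the Euler number is invariant under the cobordism given by the trace of the surgery.

Deleting the neighborhood of a point or a curve of $F$ does not change the homotopy type of $M-F$. So after a connected sum, a rim surgery or a surgery on a curve of $F$, the complement of the new fixed set contains a deformation retract of $M-F$. In particular, if $M-F$ is not spin, then neither is the new complement. Call a component of $F$ \emph{capped} if its meridian is null-homotopic in $M-F$. For the same reason, a capped component remains capped under these operations.

\begin{lemma}\label{lem:remove}
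Suppose that $F$ is a non-empty union of capped spheres of Euler number zero. Let $\widetilde X$ be the result of surgery on all of them. Then $\tau$ acts freely on $\widetilde X$, and the quotient $X$ has
\[
 \pi_1(X)\cong\pi_1(M,p)\rtimes_{\tau_*}\Z_2\qquad(p\in F).
\]
If $(M-F)/\tau$ is spin, then $X$ is spin. If $M-F$ is not spin, then $\widetilde X$ is not spin.
\end{lemma}

\begin{proof}
The manifold $X$ is obtained from $(M-\nu F)/\tau$ by filling each boundary component with $S^1\times D^3$. This does not change $\pi_1$, and every spin structure extends. Since the spheres are capped, $\pi_1(M-F)=\pi_1(M)$. Thus $\pi_1(X)$ is the group of all lifts of $1$ and $\tau$ to the universal cover of $M$, which is the stated semidirect product. The last claim holds because $\widetilde X$ contains $M-\nu F$.
\end{proof}

\section{$\Z_2$--geography for $w_2$--type (i) and $c_1^2<0$}\label{sec:odd}

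\subsection{Building blocks}
We use six simply--connected Real manifolds. The last column lists the Chern classes of their basic structures. There is exactly one basic structure for each listed class.
\[
\begin{array}{c|c|c|c|c}
\text{block}&\text{fixed set}&\text{Euler numbers}&b^+_\tau&\text{basic classes}\\\hline
Q_1&S^2&-2&2&0\\
Q_2&S^2\sqcup S^2&-2,\,-2&2&0\\
Q_0&S^2&0&2&0\\
\Sigma&S^2&0&0&0\\
\CPb&\RP^2&+1&0&\pm u,\ u^2=-1\\
T&\RP^2&-1&2&\pm u,\ u^2=+1
\end{array}
\]
The last two blocks also have the following property.
\begin{itemize}
\item[$(*)$] The two basic structures have the same degree, and they differ by a Real line bundle $L$ with $w_1(L_\R)\neq0$ on $\RP^2$.
\end{itemize}
The block $\Sigma$ is the homotopy sphere of Theorem \ref{thm:spun}. We describe the others.

\subsubsection{The quartics}
Let $Q_1\subset\CP^3$ be the quartic $x_1^4+x_2^4+x_3^4=x_0^4$, with complex conjugation. To define $Q_2$, multiply the equations of two disjoint round spheres in $\R^3$ and take a small real perturbation that is non-singular over $\C$. Let $Q_0$ be the result of surgery on a free circle in the quartic $\sum x_i^4=0$, which has no real points. The first three rows follow from Lemma \ref{lem:kahler} and Theorem \ref{thm:surgery}(b).

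\subsubsection{The projective plane}
We give $\CPb$ complex conjugation. The structures with $d=b=0$ are those whose Chern class generates $H^2(\CPb;\Z)$. They have degree one by Lemma \ref{lem:psc}. They differ by the tautological bundle, which gives $(*)$.

\subsubsection{The surface $T$}
This block is only needed when $c_1^2$ is odd. Let $f_i$, for $i=1,2$, be small generic real perturbations of the cubics $y_i(y_0^2+y_1^2+y_2^2)$. In the weighted projective space with coordinates $(x,y_1,y_2,z_1,z_2)$ of weights $(1,2,2,3,3)$, let
\[
 T=\{z_1^2=f_1(x^2,y_1,y_2),\quad z_2^2=f_2(x^2,y_1,y_2)\},
\]
with complex conjugation. This is a Kynev surface. It is smooth and simply--connected, its canonical bundle $K=\mathcal O(1)$ is ample, and $K^2=p_g=1$ \cite{Catanese}.

The real zero sets of $y_0$, $f_1$ and $f_2$ in $\RP^2$ are simultaneously isotopic to the coordinate lines. So the region $\{f_1\geq0,\ f_2\geq0\}$ in the plane $y_0=1$ is a quadrant. The real points of $T$ with $x\neq0$ form four copies of this quadrant, glued into an open disk. The curve $\{x=0\}\subset T$ is smooth, so its real points form a union of circles. Thus the fixed surface is connected and has Euler characteristic one, so it is $\RP^2$. Lemma \ref{lem:kahler} gives the last row of the table. It also gives $(*)$, since $K_\R$ is the orientation bundle of the fixed surface.

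\subsection{The construction}\label{sec:construction}
Fix $m$ and $n$ as in Theorem \ref{thm:odd}, and an integer $N\geq0$. Set
\[
 k=n-5m-4,\qquad j=\lceil k/2\rceil,\qquad h=\tfrac{m-1}2-j .
\]
Then $1\leq k\leq m-1$, so $j\geq1$ and $h\geq0$.

\subsubsection{The connected sum}
Take blocks $S_0,\dots,S_j$, where $S_0=Q_1$ and $S_i=Q_2$ for $0<i<j$. Let $S_j=Q_1$ if $k$ is even, and $S_j=T$ if $k$ is odd. For $1\leq i\leq j$, join a fixed component of $S_{i-1}$ to a fixed component of $S_i$ by a connected sum, using each component once. This leaves $j$ fixed components. Sum four copies of $\CPb$ onto each one, except that the component meeting $T$ receives only three. Finally, sum $h$ copies of $Q_0$ and $N$ copies of $\Sigma$ onto the first component.

The result $M$ is simply--connected, and $b^+_\tau(M)=2(j+1)+2h=m+1$. Its fixed components $F_1,\dots,F_j$ are copies of $\#4\RP^2$. Each has Euler number zero, since $-2-2+4=-2-1+3=0$. Each is capped, because $\CP^2-\RP^2$ retracts onto a conic and so is simply--connected.

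Let $a_{i,1},\dots,a_{i,4}$ be the basis of $H_1(F_i;\Z_2)$ given by the four projective planes, and let $u_{i,1},\dots,u_{i,4}$ be the classes $u$ of the corresponding blocks. By Theorem \ref{thm:surgery}(a), the basic structures $\fs_\epsilon$ on $M$ are indexed by $\epsilon\in\{\pm1\}^{4j}$, with
\begin{equation}\label{eq:M}
 c(\fs_\epsilon)=\sum_{i,s}\epsilon_{i,s}u_{i,s},\qquad c(\fs_\epsilon)^2=-2k,\qquad\deg(M,\fs_\epsilon)=3^NC .
\end{equation}
Here $C$ is a positive integer that does not depend on $\epsilon$.

\subsubsection{The surgeries}
On $F_i$, choose the standard chain of two-sided simple closed curves $\alpha_i,\beta_i,\alpha_i'$ in the classes
\[
 a_{i,1}+a_{i,2},\qquad a_{i,2}+a_{i,3},\qquad a_{i,3}+a_{i,4}.
\]
Thus $\alpha_i$ and $\alpha_i'$ are disjoint, and $\beta_i$ crosses each of them once. We perform three steps.
\begin{enumerate}[(1)]
\item Perform rim surgery along each $\beta_i$, obtaining $M'$.
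\item Perform surgery on each $\alpha_i$ and $\alpha_i'$ in $M'$, obtaining $M''$. The framings are chosen below.
\item Perform surgery on the fixed components of $M''$, obtaining $\widetilde X_N$.
\end{enumerate}
The curves $\alpha_i$ and $\alpha_i'$ are independent in $H_1(F_i;\Z_2)$, so compressing along them gives a connected surface of Euler characteristic two. By Section \ref{sec:remove}, the fixed components of $M''$ are therefore capped spheres of Euler number zero, and step (3) is possible. Let $X_N$ be the quotient of $\widetilde X_N$ by its free involution.

\subsubsection{The basic structures}
By $(*)$, changing the sign $\epsilon_{i,s}$ tensors $\fs_\epsilon$ by a Real line bundle $L$ for which $w_1(L_\R)$ is non-zero on $a_{i,s}$ and zero on the other basis elements. By Theorem \ref{thm:surgery}(c), the parities of $\fs_\epsilon$ along $\alpha_i$, $\beta_i$ and $\alpha'_i$ are thus recorded by the products $\epsilon_{i,1}\epsilon_{i,2}$, $\epsilon_{i,2}\epsilon_{i,3}$ and $\epsilon_{i,3}\epsilon_{i,4}$.

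Replacing $u_{i,2}$ by its negative if necessary, we may assume that rim surgery along $\beta_i$ triples the degree exactly when $\epsilon_{i,2}=\epsilon_{i,3}$. Using Theorem \ref{thm:surgery}(d,e), choose the framings in step (2) to select $\epsilon_{i,1}=\epsilon_{i,2}$ and $\epsilon_{i,3}=\epsilon_{i,4}$. Put
\[
 v_{2i-1}=u_{i,1}+u_{i,2},\qquad v_{2i}=u_{i,3}+u_{i,4}.
\]
These classes are linearly independent in $H^2_-(\widetilde X_N)=H^2_-(M)$. Theorem \ref{thm:surgery} and \eqref{eq:M} now give the following.

\begin{proposition}\label{prop:basic}
The basic structures $\ft_\delta$ on $\widetilde X_N$ are indexed by $\delta\in\{\pm1\}^{2j}$. They satisfy
\[
 c(\ft_\delta)=\sum_{s=1}^{2j}\delta_sv_s,\qquad c(\ft_\delta)^2=-2k,\qquad
 \deg(\widetilde X_N,\ft_\delta)=3^{N+g(\delta)}C,
\]
where $g(\delta)$ is the number of indices $i$ with $\delta_{2i-1}=\delta_{2i}$.\qed
\end{proposition}

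\subsection{The homeomorphism type}

\begin{lemma}\label{lem:homeo}
The manifold $X_N$ is homeomorphic to $R_{m,n}$.
\end{lemma}

\begin{proof}
We first compute the fundamental group. The complement of the curves $\beta_i$ in $M$ is simply--connected. So $\pi_1(M')$ is a free product of $j$ copies of $\pi_1(Y_J)$. The curve $\alpha_i$ crosses the $i$th copy of $Z$ once, along the fixed arc of $Y_J^\circ$. Hence it represents the conjugacy class of the branch curve $\widetilde J$ in the $i$th factor, and step (2) kills this class.

Let $G$ be the group of $J$, with meridian $\mu$ and longitude $\lambda$. Then $\pi_1(Y_J)$ has index two in $G/\langle\!\langle\mu^2\rangle\!\rangle$, and $\widetilde J$ represents $\lambda$. Since $\mu$ commutes with $\lambda$, the normal closure of $\lambda$ is the same in the two groups. So $\pi_1(Y_J)/\langle\!\langle\widetilde J\rangle\!\rangle$ has index two in $G/\langle\!\langle\mu^2,\lambda\rangle\!\rangle$. We now use, as in \cite{HKM}, that $18$--surgery on $J$ is a lens space \cite{FSlens}. The group $G/\langle\!\langle\mu^2,\lambda\rangle\!\rangle$ is a quotient of the cyclic group $G/\langle\!\langle\mu^{18}\lambda\rangle\!\rangle$, so it is abelian and hence is $\Z_2$. Therefore $\widetilde J$ normally generates $\pi_1(Y_J)$, and $M''$ is simply--connected. Lemma \ref{lem:remove} gives $\pi_1(X_N)=\Z_2$.

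Next, $M-F$ is not spin. Otherwise $w_2(M)$ would be Poincar\'e dual to a class $\sum\eta_i[F_i]$ with $\eta_i\in\Z_2$. Evaluating on a line in one of the copies of $\CPb$ attached to $F_1$ gives $\eta_1=1$. The fixed sphere of $S_0$ has square $-2$, so it is primitive, and some class in $H_2(S_0;\Z)$ meets it algebraically once. Since $S_0$ is spin, evaluating on this class gives $\eta_1=0$, a contradiction. By Section \ref{sec:remove}, $\widetilde X_N$ is not spin.

Finally, Lemma \ref{lem:numbers} gives $b_2^+(X_N)=m$ and $c_1^2(X_N)=-k$. Hence $b_2^-(X_N)=5m+4+k=n$, and the Hambleton--Kreck classification applies.
\end{proof}

\subsection{Irreducibility}

\begin{proof}[Proof of Theorem \ref{thm:odd}]
Suppose that $X_N$ is not irreducible, and let $x$ be the class given by Proposition \ref{prop:irreducible}(ii). Apply that statement to $\ft_\delta$ with $\delta=(1,\dots,1)$. By Proposition \ref{prop:basic}, we find that $x=\pm\sum_{s\in I}v_s$ for a non-empty set $I$.

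If $I$ has more than one element, choose $\delta$ to be non-constant on $I$. Then each of the two classes $c(\ft_\delta)\pm2x$ has a coefficient equal to $\pm3$. Neither is the Chern class of a basic structure, which is a contradiction.

If $I=\{s\}$, then the structure paired with $\ft_\delta$ must be $\ft_{\delta'}$, where $\delta'$ differs from $\delta$ only in position $s$. But $g(\delta')=g(\delta)\pm1$, so the two degrees differ by a factor of three. This is again a contradiction. Hence $X_N$ is irreducible.

The largest degree of a structure on $\widetilde X_N$ is a diffeomorphism invariant of $X_N$. Indeed, diffeomorphisms between these manifolds preserve orientation, since $\sigma\neq0$, and they lift equivariantly to the universal covers. This invariant equals $3^{N+j}C$, where $C$ does not depend on $N$. So the $X_N$ are pairwise non-diffeomorphic, and Lemma \ref{lem:homeo} completes the proof.
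\end{proof}

\subsection{Concluding geography graph}
Figure \ref{fig:plane} shows the first points of Theorem \ref{thm:odd}.

\begin{figure}[ht]
\centering
\begin{tikzpicture}[x=.6cm,y=.3cm]
\fill[gray!20] (0,0) rectangle (14,3);
\draw[->] (0,0)--(14.6,0) node[right]{$b_2^+$};
\draw[->] (0,-13)--(0,3.8) node[above]{$c_1^2$};
\foreach \y in {-4,-8,-12} \node[left] at (0,\y) {\tiny $\y$};
\foreach \mm in {3,5,...,13}{
  \node[above] at (\mm,0) {\tiny $\mm$};
  \pgfmathtruncatemacro{\kmax}{\mm-1}
  \foreach \kk in {1,...,\kmax} \fill[blue] (\mm,-\kk) circle (1.6pt);
}
\end{tikzpicture}
\caption{Irreducible manifolds with $\pi_1=\Z_2$ and $w_2$--type $(i)$. The constructions of \cite{BSS,AM1} lie in the shaded half-plane.}
\label{fig:plane}
\end{figure}

\section{Spin manifolds with $c_1^2<0$}\label{sec:spin}

For spin manifolds, Proposition \ref{prop:irreducible}(i) reduces irreducibility to the existence of one basic structure. The work lies in cancelling the Euler numbers of the fixed surfaces while keeping the quotient spin.

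\subsection{Spin structures away from the fixed set}
Call a Real manifold \emph{even} if $(M-F)/\tau$ is spin. Given a spin structure there, each component of $F$ is of one of two kinds, according to whether or not the spin structure extends across its image in $M/\tau$. Twisting by the class of the double cover changes the kind of every component, since this class is non-zero on all meridians.

A connected sum glues the quotient complements along $(S^3-S^1)/\tau$, which retracts onto a meridian. So the spin structures match if the two fixed components are of the same kind. It follows that a connected sum of even manifolds is even. An even manifold also remains even under a \emph{self-sum} joining two components of the same kind. Here a self-sum removes balls about two fixed points and identifies their boundaries equivariantly, reversing orientation.

\subsection{Building blocks}

\begin{lemma}\label{lem:A}
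There is an even Real manifold $A\cong K3\#6(S^1\times S^3)$ whose fixed set consists of two spheres of Euler number $-8$. It has $b^+_\tau=2$ and a basic structure with $c=0$. The involution acts trivially on $\pi_1(A,p)$, for $p$ a fixed point.
\end{lemma}

\begin{proof}
Take four horizontal and four vertical lines in $\CP^1\times\CP^1$, and let $W$ be the blow-up at their sixteen intersection points. The proper transforms $H_1,\dots,H_4,V_1,\dots,V_4$ are disjoint spheres of square $-4$, and their sum is $-2K_W$. The double cover branched along them is a Kummer $K3$ surface. Its fixed set consists of eight spheres of square $-2$, and $b^+_\tau=3-b_2^+(W)=2$. Modulo two, both $w_2(W)$ and $\sum[H_i]$ equal the sum of the sixteen exceptional classes. So the complement of the $H_i$ has a spin structure that extends across none of them. Thus the $K3$ surface is even, the $H_i$ are all of one kind, and the $V_i$ are all of the other.

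Form $A$ by three self-sums joining the spheres over the $H_i$ into one sphere, and three more joining those over the $V_i$. Then $A$ is even and has the stated fixed set. Its fundamental group is generated by loops that run in the $K3$ surface from $p$ to a fixed point, cross a self-sum within the fixed set, and return in the $K3$ surface. As $K3$ is simply--connected, $\tau$ preserves the homotopy class of each such loop. In particular $H^1_-(A)=0$.

Fix a lift of $\tau$ to the spin structure of $K3$. Near a fixed point it is the lift of the rotation through $+\pi$ for one of the two orientations of the normal plane. Perform each self-sum by a map that matches these normal orientations. Then the lift extends to a spin structure on $A$. The resulting Real spin structure has $d=b=2$, so it is basic by Theorem \ref{thm:baraglia}(ii).
\end{proof}

The next block plays the role of eight copies of $\CPb$.

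\begin{lemma}\label{lem:P}
There is a simply--connected even Real manifold $P$ whose fixed set is a capped sphere of Euler number $+8$. It has $b^+_\tau=0$ and a basic structure with $c^2=-8$.
\end{lemma}

\begin{proof}
Let $D$ be the double cover of $\CP^1\times\CP^1$ branched along a smooth curve of bidegree $(2,2)$, with its deck transformation. It is a del Pezzo surface of degree four. Its fixed set is an anticanonical torus of square $4$, which is capped because an exceptional curve meets it once. In a suitable standard basis $\ell,e_1,\dots,e_5$ of $H^2(D;\Z)$, the two rulings pull back to the conic classes
\[
 \ell-e_1\qquad\text{and}\qquad2\ell-e_2-e_3-e_4-e_5 .
\]
These span the invariant part of $H^2(D;\R)$, so $b^+_\tau(D)=0$. The characteristic class $c=\ell-e_1-e_2-e_3-e_4+e_5$ is orthogonal to both. Hence $\tau^*c=-c$, and $c$ is the Chern class of a structure. Since $c^2=-4=\sigma(D)$, this structure is basic by Theorem \ref{thm:baraglia}(i).

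The connected sum $D\#D$ thus has a basic structure with $c^2=-8$. Its fixed surface $F$ has genus two and Euler number $8$, and its quotient $\#2(S^2\times S^2)$ is spin. The normal bundle of $F$ in the cover is a square root of its normal bundle in the quotient, so $F$ inherits a spin structure. This is a connected sum of two copies of one spin torus, so its Arf invariant is zero. Therefore $F$ contains two disjoint, homologically independent simple closed curves on which the spin structure bounds.

Perform surgery on these two curves, choosing the framings by Theorem \ref{thm:surgery}(d) so that our basic structure survives. Call the result $P$. In the quotient, each curve is framed by its normal in $F$, together with a framing of the normal bundle of $F$ that lifts to the square root. By the choice of curves, the spin structure of the quotient induces the bounding spin structure on each framed curve. So it extends over the surgeries, and $P/\tau$ is spin. The remaining properties follow from Section \ref{sec:remove}.
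\end{proof}

\begin{lemma}\label{lem:E}
There is a simply--connected Real manifold $E$ with a free involution and spin quotient. It has $b^+_\tau=4$ and a basic structure with $c^2=0$.
\end{lemma}

\begin{proof}
Let $\tau$ act on $\CP^2\times\CP^1$ by conjugation on the first factor and the antipodal map on the second. It lifts antilinearly to $\mathcal O(p,q)$ with square $(-1)^q$. So there is a smooth invariant hypersurface $E$ of bidegree $(3,4)$. It is simply--connected, with $K=\mathcal O(0,2)$, $K^2=0$ and $p_g=3$. Lemma \ref{lem:kahler} provides the basic structure.

The surface $E$ has a unique spin structure, and $E/\tau$ is spin if the lifts of $\tau$ to it have square $+1$. Suppose they have square $-1$. Then the Real spin structure differs from the canonical structure by a Real line bundle whose underlying complex bundle is $\mathcal O(0,1)$. So $\mathcal O(0,1)|_E$ has antilinear isometric lifts of $\tau$ with both squares $+1$ and $-1$. Their ratio is a map $g\colon E\to S^1$ with $g\circ\tau=-g$. Since $E$ is simply--connected, $g=e^{if}$ for a real function $f$. Then $f\circ\tau-f$ is a non-zero constant, which is impossible because $\tau$ changes its sign.
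\end{proof}

\subsection{The construction}

\begin{proof}[Proof of Theorem \ref{thm:spin}]
Sum a copy of $P$ onto each of the two fixed spheres of $A$, and let $M$ be a connected sum of $k$ copies of the result. Then $M$ is even, and its fixed components are capped spheres of Euler number zero. By Theorem \ref{thm:surgery}(a), it has $b^+_\tau=2k$ and a basic structure with $c^2=-16k$. Its fundamental group is free on generators $x_1,\dots,x_{6k}$, and $\tau$ acts trivially on it.

By Lemma \ref{lem:remove}, surgery on the fixed spheres gives a free involution whose quotient $X'$ is spin, with
\[
 \pi_1(X')=\langle x_1,\dots,x_{6k}\rangle\times\langle\mu\mid\mu^2\rangle .
\]
The double cover corresponds to the first factor. Choose disjoint embedded loops in $X'$ representing the elements $x_i\mu$, and the elements $x_ix_j\mu$ for $i<j$. There are $3k(6k+1)$ of these loops, and each is covered by a free circle. Take a circle sum with a copy of $E$ along each of these circles. Let $\widetilde X$ be the result and let $X$ be its quotient.

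In the quotient, each circle sum amalgamates the fundamental group with $\pi_1(E/\tau)=\Z_2$, identifying the loop with the generator. Its effect is to kill the square of the loop. So we have imposed $x_i^2=1$ and $(x_ix_j)^2=1$, and
\[
 \pi_1(X)=(\Z_2)^{6k+1}.
\]
The two spin structures of $E/\tau$ differ along its generating loop, so in each circle sum one of them matches the spin structure of $X'$. Hence $X$ is spin.

By Theorem \ref{thm:surgery}(a,b), $\widetilde X$ has a basic structure with $c^2=-16k$. Proposition \ref{prop:irreducible}(i) shows that $X$ is irreducible, and Lemma \ref{lem:numbers} gives $c_1^2(X)=-8k$.

For $k=1$ we have $b^+_\tau(\widetilde X)=2+21\cdot4=86$, so $b_2^+(X)=85$. The equation $c_1^2=4(b_2^++1)+\sigma$ gives $\sigma(X)=-352$. The intersection form is therefore $44(-E_8)\oplus85H$.
\end{proof}

\end{document}
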